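\documentclass{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ex}[theo]{Example}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ev}{ev}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ot}{\otimes}
\newcommand{\LU}{\mathsf{LU}}

\title{\bf The multipartite entanglement spectrum:\\ a Thoma theorem for trace-invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The entanglement of a bipartite pure state is described by its Schmidt coefficients, and Thoma's theorem says what this description becomes in unbounded dimension. We prove the corresponding theorem for any number $D$ of parties. The trace-invariants of a state define a function on $D$-colored graphs that is multiplicative and positive definite. We classify all functions with these two properties, or equivalently all spherical functions of the product of $D$ infinite symmetric groups relative to its diagonal. They correspond to even unit vectors in $\bigoplus_\pi\bigotimes_{B\in\pi}K_B$, up to unitaries on each $K_B$. Here $\pi$ runs over the partitions of the parties and the $K_B$ are $\mathbb Z_2$-graded Hilbert spaces. The limits of quantum states are exactly the vectors without odd factors, and each is a limit of superpositions of hypergraph-tensor states. We deduce the completion of the space of all local unitary classes in an operational metric, a Positivstellensatz for trace-invariants, a dimension-free de Finetti theorem, and the asymptotic support of Kronecker coefficients with unboundedly many rows and columns.
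\end{abstract}

\tableofcontents

\section{Introduction and summary of the main results}

A bipartite pure state is determined, up to local unitary ($\LU$) transformations, by its Schmidt coefficients. This spectrum makes no reference to the dimension of the state space, so it can be used to compare states of different sizes and to take limits. For three or more parties, the power sums of the spectrum are replaced by \emph{trace-invariants}, which are polynomials labeled by edge-colored graphs. Carrozza, Chevrier and Lionni \cite{CCL} have recently developed multipartite entanglement theory on this basis. They stress that a counterpart of the spectrum itself is missing, and they ask for an operational metric on $\LU$-classes expressed through trace-invariants \cite[Secs.~1 and 2.3]{CCL}.

\medskip

We first recall the bipartite picture. The connected graphs are the cycles $C_k$, and $\tr_{C_k}(\psi)=\sum_i p_i^k$, where the $p_i$ are the eigenvalues of a reduced state. When the dimension grows, part of the weight may spread over more and more eigenvalues. The limits are then $\sum_i\alpha_i^k$ for $k\ge2$, with $\sum_i\alpha_i\le1$. Thoma's theorem \cite{Thoma} says that positivity alone nearly forces this form. If values $t(C_k)$, with $t(C_1)=1$, extend multiplicatively to a positive definite function on every symmetric group, then
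\begin{equation}\label{eq:thoma}
t(C_k)=\sum_i\alpha_i^k+(-1)^{k-1}\sum_j\beta_j^k\quad(k\ge2)\,,\qquad \alpha_i,\beta_j\ge0\,,\quad \sum_i\alpha_i+\sum_j\beta_j\le1\,.
\end{equation}
The parameters are unique, and the $\beta_j$ describe fermionic degrees of freedom.

\medskip

For $D\ge3$, the graphs proliferate and there is no matrix to diagonalize. We address three questions.
\begin{enumerate}[label=(\roman*)]
\item\label{Q1} Which assignments of values to colored graphs are consistent with positivity, and what replaces $(\alpha,\beta)$?
\item\label{Q2} Which of these assignments are limits of quantum states?
\item\label{Q3} Which inequalities between trace-invariants hold in every dimension?
\end{enumerate}

Question \ref{Q1} is a classification problem in representation theory. For $D=2$, other proofs and realizations of Thoma's theorem were given by Vershik and Kerov \cite{VK}, Olshanski \cite{Ol} and Okounkov \cite{Ok}. For $D\ge3$, Neretin \cite{Ne1,Ne2} studied the group $S_\infty^D$ with its diagonal subgroup. He organized the double cosets into a category and constructed spherical functions from tensors and super tensors. To our knowledge, no classification was known for any $D\ge3$.

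Questions \ref{Q2} and \ref{Q3} parallel the theory of graph limits \cite{LS1,LS2}. For tensor networks, Szegedy \cite{Sz} characterized finite-dimensional real models by reflection positivity, and Regts and Schrijver \cite{RS} proved a weak compactness theorem for limits of such models. Dimension-free entanglement criteria built from trace-invariants were studied recently in Ref.~\cite{MGN}.

\medskip

Here is a summary of our results.

\medskip

In {\bf Sec.~\ref{sec:spectra}}, we define a \emph{spectrum} of $D$ parties. It assigns a graded Hilbert space $K_B$ to every set $B$ of parties, and a tensor in $\bigotimes_{B\in\pi}K_B$ to every partition $\pi$. A vector of $K_B$ stands for a state of the parties in $B$ that is infinitely entangled across every cut of $B$. Our main result, Thm.~\ref{th:main}, states that spectra give a complete and irredundant answer to question \ref{Q1}, for every $D$.

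\medskip

In {\bf Sec.~\ref{sec:exist}}, we prove that every consistent assignment comes from a spectrum. We attach a tensor category to the assignment, building on Neretin's category. Realizing such a category by vector spaces is a known way of recovering tensors from their invariants (see e.g.\ Ref.~\cite{Meir}). The obstacle here is that the parties may be infinite-dimensional, so that their objects have no duals and the Doplicher--Roberts theorem \cite{DR} does not apply to them. We overcome it by decomposing the state into \emph{primitive pieces}, which do have duals and which cannot be partially contracted with one another (Lem.~\ref{lem:orth}). The discreteness argument in Lem.~\ref{lem:schmidt} is modeled on Okounkov's \cite{Ok}.

\medskip

In {\bf Sec.~\ref{sec:unique}}, we reconstruct the spectrum from the trace-invariants, which proves its uniqueness.

\medskip

In {\bf Sec.~\ref{sec:appl}}, we answer question \ref{Q2} (Thm.~\ref{th:ordinary}), identify the completion of the set of all $\LU$-classes in an operational metric (Cor.~\ref{cor:metric}), and answer question \ref{Q3} (Cor.~\ref{cor:pos}). We then derive a de Finetti theorem that is uniform in the dimension (Cor.~\ref{cor:dF}). Finally, we extend the correspondence between Kronecker coefficients and marginal spectra \cite{CHM,Kl} to arbitrary Young diagrams (Cor.~\ref{cor:kron}).

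\medskip

Our results concern trace-invariants without rescaling. They do not classify the exponents with which invariants decay at large dimension, which are also studied in Ref.~\cite{CCL}, and we give no convergence rates.

\section{Trace-invariants, characters and spectra}\label{sec:spectra}

\subsection{Characters}

Fix $D\ge2$ and write $[D]=\{1,\dots,D\}$. A \emph{colored graph} is a finite bipartite multigraph, with white and black vertices, in which every vertex meets exactly one edge of each color $c\in[D]$. We denote by $\cG_D$ the set of colored graphs up to isomorphism, including the empty one. The graph with two vertices is the \emph{dipole}.

A tuple $g=(g_1,\dots,g_D)\in S_k^D$ defines a graph $G(g)$, whose edge of color $c$ at the white vertex $i$ ends at the black vertex $g_c(i)$. The tuple acts on $(H_1\ot\cdots\ot H_D)^{\ot k}$, with $g_c$ permuting the copies of $H_c$. The trace-invariants of a unit vector $\psi\in H_1\ot\cdots\ot H_D$ are
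\begin{equation}\label{eq:tr}
\tr_{G(g)}(\psi)=\langle\psi^{\ot k},g\,\psi^{\ot k}\rangle\,.
\end{equation}
They determine its $\LU$-class \cite[Sec.~2.3]{CCL}. For a function $t$ on $\cG_D$, we abbreviate $t(G(g))$ to $t(g)$.

\begin{defi}
A \emph{character} is a function $t:\cG_D\to\mathbb C$ such that:
\begin{enumerate}[label=\textup{(C\arabic*)}]
\item\label{C1} $t(G\sqcup G')=t(G)\,t(G')$, and $t$ equals $1$ on the dipole;
\item\label{C2} $\sum_{g,h\in S_k^D}\bar z_g z_h\,t(g^{-1}h)\ge0$ for all $k$ and all complex numbers $z_g$.
\end{enumerate}
\end{defi}

By Schur--Weyl duality, the tuples $g$ span the observables on $k$ copies that can be measured without local reference frames. Condition \ref{C2} says that such measurements have nonnegative probabilities. Characters are bounded by $1$ and form a compact set for pointwise convergence. They are exactly the spherical functions of $S_\infty^D$ relative to its diagonal (Prop.~\ref{prop:mix}).

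\subsection{Spectra}

A \emph{super Hilbert space} is a $\mathbb Z_2$-graded Hilbert space. Tensor factors are always exchanged with the sign rule $a\ot b\mapsto(-1)^{|a||b|}b\ot a$. With this rule, Eq.~\eqref{eq:tr} defines a character for every even unit vector in a product of super Hilbert spaces.

\begin{defi}
A \emph{spectrum} consists of separable super Hilbert spaces $K_B$, possibly zero, for $\emptyset\ne B\subset[D]$, together with an even unit vector
\begin{equation}
\Xi=(\Xi_\pi)_\pi\in\bK:=\bigoplus_{\pi}\ \bigotimes_{B\in\pi}K_B\,,
\end{equation}
where $\pi$ runs over the partitions of $[D]$. Let $r_B$ be the sum, over all $\pi\ni B$, of the reduced operators of $\Xi_\pi$ on $K_B$. It is an even, positive, trace-class operator.

The spectrum is \emph{minimal} if every $r_B$ is injective, and \emph{ordinary} if every $K_B$ is purely even. Two spectra are \emph{equivalent} if even unitaries $K_B\to K'_B$ carry one to the other.
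\end{defi}

A \emph{bundling} of a graph $G$ is a choice of a partition $\pi_v$ of $[D]$ at each vertex $v$, subject to one rule. For every $B\in\pi_v$, the edges at $v$ with colors in $B$ must all end at the same vertex $v'$, and $B$ must belong to $\pi_{v'}$.

Place an even vector $u_v\in\bK$ at each vertex. Given a bundling, take the tensor product of the components $(u_v)_{\pi_v}$ over the white vertices, and move each factor $K_B$ along its bundle of edges. Then take the inner product with the corresponding tensor product over the black vertices. We denote by $\ev_G((u_v)_v)$ the sum of these numbers over all bundlings, and we set
\begin{equation}
t_\Xi(G):=\ev_G(\Xi,\dots,\Xi)\,.
\end{equation}
The evaluation is a matrix element of an operator on $\bK^{\ot k}$ that kills some summands and maps the others unitarily onto distinct summands. Therefore
\begin{equation}\label{eq:bound}
|\ev_G((u_v)_v)|\le\prod_v\|u_v\|\,.
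\end{equation}
Removing the kernels of the $r_B$ makes a spectrum minimal without changing $t_\Xi$.

\begin{theo}\label{th:main}
For every $D\ge2$, the map $\Xi\mapsto t_\Xi$ is a bijection from the equivalence classes of minimal spectra onto the characters.
\end{theo}

\begin{ex}
For $D=2$, the component in $K_{\{1\}}\ot K_{\{2\}}$ has even Schmidt weights $\alpha_i$ and odd Schmidt weights $\beta_j$. The component in $K_{\{1,2\}}$ carries the remaining weight. We recover Eq.~\eqref{eq:thoma}.
\end{ex}

\begin{ex}\label{ex:three}
For $D=3$, the space $K_{\{1,2\}}$ occurs only in the summand $K_{\{1,2\}}\ot K_{\{3\}}$. Up to equivalence, that component is determined by its reduced operator $\tau_3$ on $K_{\{3\}}$. A tripartite spectrum therefore consists of an even tensor $\xi\in K_{\{1\}}\ot K_{\{2\}}\ot K_{\{3\}}$ and three even positive operators $\tau_c$ on $K_{\{c\}}$, with
\[
\|\xi\|^2+\tr\tau_1+\tr\tau_2+\tr\tau_3\le1\,.
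\]
These data are taken up to simultaneous local unitaries, so the position of the $\tau_c$ relative to $\xi$ matters.
\end{ex}

\subsection{Spectra as limits of hypergraph-tensor superpositions}

Following Ref.~\cite{CCL}, a \emph{hypergraph-tensor state} is a tensor product of GHZ states shared by sets of parties.

\begin{prop}\label{prop:approx}
For every spectrum $\Xi$, the function $t_\Xi$ is a character. If $\Xi$ is ordinary, then $t_\Xi$ is a pointwise limit of the trace-invariants of finite superpositions of hypergraph-tensor states.
\end{prop}

\begin{proof}
By Eq.~\eqref{eq:bound}, we may assume that each $K_B$ is finite-dimensional, with a homogeneous orthonormal basis $(e_{B,a})_a$. Put $N_B=N$ if $|B|\ge2$ and $N_B=1$ otherwise. Let $H_c$ have the orthonormal basis $|B,a,x\rangle$, with $B\ni c$ and $1\le x\le N_B$. This vector has the parity of $e_{B,a}$ if $c=\min B$, and is even otherwise. Define even isometries $w_B$ and a unit vector $\psi_N$ by
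\[
w_B\,e_{B,a}=N_B^{-1/2}\sum_x\bigotimes_{c\in B}|B,a,x\rangle\,,\qquad \psi_N=\sum_\pi\Bigl(\bigotimes_{B\in\pi}w_B\Bigr)\Xi_\pi\,.
\]
Expand $\tr_G(\psi_N)$ by choosing a partition at each vertex. A term vanishes unless the color of each edge lies in the same block at both of its ends. In that case, the vertices having $B$ as a block, together with their edges of colors in $B$, form a $|B|$-colored graph. Let it have $k_B$ white vertices and $\kappa_B$ components.

The sums over the indices $x$ give $\prod_BN_B^{\kappa_B-k_B}$, and the remaining factor does not depend on $N$. As $N\to\infty$, a term survives only if all these components have two vertices, which means that the partitions form a bundling. Its value is then the corresponding term of $t_\Xi(G)$. Hence $\tr_G(\psi_N)\to t_\Xi(G)$, and $t_\Xi$ is a limit of characters. If $\Xi$ is ordinary, expanding it in the basis $(e_{B,a})$ exhibits $\psi_N$ as the required superposition.
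\end{proof}

\section{Every character comes from a spectrum}\label{sec:exist}

\subsection{The tensor category of a character}

A \emph{word} is a finite sequence of colors. An \emph{open graph} $f:w\to w'$ has inputs listed by the word $w$ and outputs listed by $w'$. Each of its white vertices emits one line of every color, and each black vertex absorbs one line of every color. Every line runs from an input or a white vertex to an output or a black vertex.

Open graphs are composed by gluing and tensored by juxtaposition. The adjoint $f^*$ is the mirror image, with white and black exchanged. Their linear combinations form a symmetric tensor $*$-category. We write $\one$ for the empty word, $V_B$ for the word that lists $B$, and $\Psi:\one\to V_{[D]}$ for the single white vertex. The open graphs $\one\to\one$ are the colored graphs. Every open graph is a composite of permutations of legs and of morphisms $1\ot\Psi$ and $1\ot\Psi^*$.

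\begin{lem}\label{lem:pos}
Let $t:\cG_D\to\mathbb C$ satisfy \ref{C2} and be unchanged by adding dipoles. Then $t(x^*x)\ge0$ for every linear combination $x$ of open graphs $\one\to w$.
\end{lem}

\begin{proof}
If $x\ne0$, all colors occur equally often in $w$, so we may take $w=V_{[D]}^{\ot m}$. After adding dipoles, we can write $x=\sum_az_ax_a$ with
\[
x_a=(1_w\ot\Psi^{*\ot l})\,g_a\,\Psi^{\ot(m+l)}\,,\qquad g_a\in S_{m+l}^D\,.
\]
Choose disjoint sets $I_1,\dots,I_J$ of $l$ integers larger than $m$. Let $g_a^{(j)}$ be the copy of $g_a$ that acts on $\{1,\dots,m\}\cup I_j$. For $j\ne j'$, the graph of $(g_a^{(j)})^{-1}g_b^{(j')}$ is $x_a^*x_b$, up to dipoles. Applying \ref{C2} to $J^{-1}\sum_{j,a}z_ag_a^{(j)}$ gives $0\le(1-1/J)\,t(x^*x)+O(1/J)$. Let $J\to\infty$.
\end{proof}

Fix a character $t$ for the rest of this section. Let $\mathcal H_w$ be the Hilbert space obtained from the open graphs $\one\to w$ and the form $t(x^*y)$. Permutations of legs act unitarily on these spaces. The morphism $1\ot\Psi$ acts isometrically, and $1\ot\Psi^*$ acts as its adjoint. Every open graph therefore acts as a contraction.

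For a linear combination $f:w\to w'$, let $\|f\|$ be the supremum, over all words $z$, of the norm of $f\ot1_z:\mathcal H_{wz}\to\mathcal H_{w'z}$. This is a $C^*$-seminorm, and $\|f\ot f'\|\le\|f\|\,\|f'\|$. We divide by the null morphisms, complete, and adjoin finite direct sums and ranges of projections. The result is a symmetric $C^*$-tensor category $\cC$. By \ref{C1}, a colored graph $G$ acts as the scalar $t(G)$. Hence
\begin{equation}\label{eq:scalar}
\End(\one)=\mathbb C\,,\qquad G=t(G)\quad\text{in }\cC\,.
\end{equation}
We leave reorderings of tensor factors implicit. We use freely that, in a symmetric tensor category, the value of an acyclic diagram depends only on which legs are connected \cite{JS}.

An object $P$ is called \emph{finite} if it has a dual. This means that there are morphisms $\eta:\one\to P\ot\bar P$ and $\epsilon:\bar P\ot P\to\one$ with $(1\ot\epsilon)(\eta\ot1)=1_P$ and $(\epsilon\ot1)(1\ot\eta)=1_{\bar P}$. They allow us to \emph{bend} a leg of type $P$ from input to output, which is an invertible operation. We need two published facts about a symmetric $C^*$-tensor category with $\End(\one)=\mathbb C$, direct sums and subobjects.
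\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} Finite objects are closed under tensor products, direct sums, subobjects and duals, and their endomorphism algebras are finite-dimensional \cite{LR}.
\item\label{F2} (Doplicher--Roberts \cite{DR}; see also Ref.~\cite{Mu}.) There is a linear, $*$-preserving, unitary symmetric tensor functor $F$ from the full subcategory of finite objects to the category of finite-dimensional super Hilbert spaces and even maps.
\end{enumerate}
The objects $V_{\{c\}}$ need not be finite.

\subsection{Schmidt decomposition in the category}

For $u:\one\to X\ot Y$, define
\begin{equation}
\rho_X(u):=(1_X\ot u^*)\,(\mathrm{swap}_{X,X}\ot1_Y)\,(1_X\ot u)\in\End(X)\,,
\end{equation}
and define $\rho_Y(u)$ in the same way. This definition uses no duals. In Hilbert spaces it gives the reduced density matrix. In super Hilbert spaces it gives that matrix multiplied by the parity operator. The morphism $\rho_X(u)$ is self-adjoint, and comparing diagrams shows that, for $a\in\End(X)$,
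\begin{equation}\label{eq:rho}
\|\rho_X(u)\|\le\|u\|^2\,,\qquad \rho_X\bigl((a\ot1)u\bigr)=a\,\rho_X(u)\,a^*\,,\qquad (\rho_X(u)\ot1)\,u=(1\ot\rho_Y(u))\,u\,.
\end{equation}

\begin{lem}\label{lem:schmidt}
If $\rho_X(u)\ne0$, there are finite objects $P,Q$ and isometries $i:P\to X$ and $j:Q\to Y$ such that $(i\ot j)^*u\ne0$.
\end{lem}

\begin{proof}
Write $\rho=\rho_X(u)$. Let $\lambda_1,\dots,\lambda_n$ be distinct points of its spectrum. Choose continuous functions $f_s:\mathbb R\to[0,1]$ with disjoint supports and $f_s(\lambda_s)=1$. By Eq.~\eqref{eq:rho},
\[
\sum_s|\lambda_s|\le\sum_s\|f_s(\rho)\,\rho\,f_s(\rho)\|\le\sum_s\|(f_s(\rho)\ot1)u\|^2\le\|u\|^2\,.
\]
So the spectrum of $\rho$ can accumulate only at $0$, and the same holds for $\rho_Y(u)$.

Fix a nonzero spectral value $\lambda$ of $\rho$. The spectral projections $p$ of $\rho$ and $q$ of $\rho_Y(u)$ at $\lambda$ exist by continuous functional calculus. The last identity in Eq.~\eqref{eq:rho} gives $(p\ot1)u=(1\ot q)u$. Write $p=ii^*$ and $q=jj^*$, with isometries $i:P\to X$ and $j:Q\to Y$, and put $v=(i\ot j)^*u$. Then $\rho_P(v)=\lambda1_P$ and $\rho_Q(v)=\lambda1_Q$. In particular $v\ne0$.

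Let $\epsilon:Q\ot P\to\one$ be $v^*$ composed with the swap. The composites $(1\ot\epsilon)(v\ot1)$ and $(\epsilon\ot1)(1\ot v)$ are the same diagrams as $\rho_P(v)$ and $\rho_Q(v)$. Hence $\eta=v/\lambda$ and $\epsilon$ make $P$ and $Q$ dual to each other.
\end{proof}

\begin{lem}\label{lem:vanish}
Let $u:\one\to X\ot Y$ satisfy $\rho_X(u)=0$, and let $v:\one\to X\ot Z$ be arbitrary. Then the morphism $m:Z\to Y$, obtained by feeding the $X$ leg of $u$ into $v^*$, is zero.
\end{lem}

\begin{proof}
The diagram $m^*m$ has four boxes $u,u^*,v,v^*$. The $Y$ leg of $u$ enters $u^*$. The $X$ leg of $v$ enters $u^*$, and the $X$ leg of $u$ enters $v^*$. The same diagram is obtained by applying $v$ first, then $\rho_X(u)$ to its $X$ leg, and then $v^*$ to that leg and to the input $Z$. Hence $m^*m=0$.
\end{proof}

\subsection{Primitive pieces}

\begin{defi}
A \emph{piece} on $B\subset[D]$ is a morphism $u:P\to V_B$ with $P$ finite. It is \emph{primitive} if $(u_1\ot u_2)^*u=0$ for every splitting $B=B_1\sqcup B_2$ into nonempty sets and all pieces $u_1$ on $B_1$ and $u_2$ on $B_2$.
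\end{defi}

Pieces on a single color are primitive. Primitivity is preserved by sums and by composition on the right.

\begin{lem}\label{lem:dense}
Every piece $u:P\to V_B$ is a norm limit of finite sums of morphisms $(\bigotimes_{A\in\pi}u_A)\,s$. Here $\pi$ is a partition of $B$, each $u_A:P_A\to V_A$ is a primitive piece, and $s:P\to\bigotimes_{A\in\pi}P_A$.
\end{lem}

\begin{proof}
By \ref{F1}, the algebra $\End(P)$ is finite-dimensional, so it has a faithful positive trace $\tau$. The form $\tau(u^*u')$ makes $\Hom(P,V_B)$ a Hilbert space, with a norm equivalent to the given one. Let $\mathcal S$ be the closed span of the morphisms $(u_1\ot u_2)s$, over all splittings of $B$, all pieces $u_1,u_2$ and all $s$.

If $u$ is orthogonal to $\mathcal S$, the choice $s=(u_1\ot u_2)^*u$ gives $\tau(s^*s)=0$, so $u$ is primitive. Every piece is therefore the sum of a primitive piece and an element of $\mathcal S$. Apply induction on $|B|$ to the pieces $u_1$ and $u_2$.
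\end{proof}

The next lemma is the source of the bundling rule.

\begin{lem}\label{lem:orth}
Let $u_1,\dots,u_n$ and $v_1,\dots,v_{n'}$ be primitive pieces. Let $g$ be a color-preserving bijection from the output legs of the $u_a$ to the output legs of the $v_b$. Then
\[
(v_1\ot\cdots\ot v_{n'})^*\,g\,(u_1\ot\cdots\ot u_n)=0\,,
\]
unless $g$ maps the legs of each $u_a$ exactly onto the legs of some $v_b$.
\end{lem}

\begin{proof}
Suppose that $g$ does not have this property. After taking adjoints if necessary, some $u=u_a:P\to V_B$ sends a nonempty proper subset $B_1\subset B$ of its legs to some $v=v_b:Q\to V_{B'}$, and its other legs $B_2$ elsewhere. Put $X=V_{B_1}$ and $Y=V_{B_2}\ot\bar P$. Bend the domain of $u$ to obtain $\tilde u:\one\to X\ot Y$.

We claim that $\rho_X(\tilde u)=0$. Let $i:P_1\to X$ and $j:P_2\to Y$ have finite domains. Bending the $\bar P$ leg of $j$ gives a piece $u_2:P_2\ot P\to V_{B_2}$. The morphism $(i\ot j)^*\tilde u$ is obtained from $(i\ot u_2)^*u$ by closing the leg $P$ into a loop. It vanishes because $u$ is primitive. The claim now follows from Lem.~\ref{lem:schmidt}.

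Bend the domain of $v$ as well, apply Lem.~\ref{lem:vanish}, and undo both bendings. We find that the partial contraction of $u$ with $v^*$ along $B_1$ is zero. The morphism in the statement factors through it: apply the other $u_{a'}$ first, then this partial contraction, and then the other $v_{b'}^*$.
\end{proof}

\subsection{Proof of existence}

\begin{prop}\label{prop:exist}
There is a spectrum $\Xi$ such that $t=t_\Xi$.
\end{prop}

\begin{proof}
The morphism $\Psi$ is a piece on $[D]$ with domain $\one$. By Lem.~\ref{lem:dense}, it is the limit of a sequence $\Psi^{(n)}$ of finite sums of products of primitive pieces.

For each $B$, collect the primitive pieces on $B$ that occur in $\Psi^{(1)},\dots,\Psi^{(n)}$ into one primitive piece $u$, defined on the direct sum of their domains. The morphism $u^*u$ lies in a finite-dimensional algebra, so $u$ has a polar decomposition. This gives a primitive isometry $w_B^{(n)}:P_B^{(n)}\to V_B$ with the same range as $u$. We can then write
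\[
\Psi^{(n)}=\sum_\pi\Bigl(\bigotimes_{B\in\pi}w_B^{(n)}\Bigr)s_\pi^{(n)}\,,\qquad s_\pi^{(n)}:\one\to\bigotimes_{B\in\pi}P_B^{(n)}\,.
\]
The ranges increase with $n$, so there are isometries $P_B^{(n)}\to P_B^{(n+1)}$ compatible with the $w_B^{(n)}$. Apply the functor $F$ of \ref{F2}. Let $K_B$ be the completed union of the super Hilbert spaces $F(P_B^{(n)})$, and let $\Xi^{(n)}\in\bK$ be the even vector with components $F(s_\pi^{(n)})$.

Place a morphism of the form $\sum_\pi(\bigotimes_Bw_B^{(n)})s_\pi$ at each vertex of a colored graph $G$, using adjoints at black vertices. Expand over the choices of partitions. By Lem.~\ref{lem:orth}, only bundlings contribute. In a bundling, each bundle of edges gives $(w_B^{(n)})^*w_B^{(n)}=1$. What remains is a diagram made of the $s_\pi$, their adjoints and permutations of finite objects, and $F$ preserves its value. Therefore the value of $G$ in $\cC$ equals $\ev_G$ of the corresponding vectors of $\bK$.

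For the dipole, this identity gives $\|\Xi^{(n)}\|=\|\Psi^{(n)}\|$ and $\|\Xi^{(n)}-\Xi^{(n')}\|=\|\Psi^{(n)}-\Psi^{(n')}\|$. Hence $\Xi^{(n)}$ converges to an even unit vector $\Xi$. For a general graph $G$, place $\Psi^{(n)}$ at every vertex and let $n\to\infty$. By Eqs.~\eqref{eq:scalar} and \eqref{eq:bound}, we obtain $t(G)=t_\Xi(G)$.
\end{proof}

\section{Reconstruction of the spectrum from trace-invariants}\label{sec:unique}

The value $t_\Xi(G)$ mixes several bundlings. To prove uniqueness, we separate them with the help of larger graphs.

\subsection{Covariants}

Let $\emptyset\ne B\subsetneq[D]$, with complement $\bar B$. Write $\bK_B=\bigoplus_\pi\bigotimes_{A\in\pi}K_A$, where $\pi$ now runs over the partitions of $B$. Then $\bK_B\ot\bK_{\bar B}$ is the part of $\bK$ in which no block meets both $B$ and $\bar B$.

For even vectors $u,u',v\in\bK$, we define $T_B(u,u',v)\in\bK$ as follows. Project all three vectors onto $\bK_B\ot\bK_{\bar B}$. Contract the $B$ factor of $v$ and the $\bar B$ factor of $u$ with the conjugate of $u'$. The result carries the $B$ factor of $u$ and the $\bar B$ factor of $v$. The operation is bounded, and
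\begin{equation}\label{eq:T}
T_B(u,u,\cdot)=\bigl(\theta\,\tr_{\bK_{\bar B}}|\hat u\rangle\langle\hat u|\bigr)\ot1\quad\text{on }\bK_B\ot\bK_{\bar B}\,,
\end{equation}
where $\hat u$ is the projection of $u$ and $\theta$ is the parity operator. It vanishes on the orthogonal complement.

Placing $T_B(u,u',v)$ at a vertex of $G$ has the same effect as replacing that vertex by the three-vertex open graph that describes this contraction. Indeed, at each of the three new vertices, the edges with colors in $B$ and those with colors in $\bar B$ lead to different vertices. In a bundling, no block at these vertices can therefore meet both $B$ and $\bar B$.

A \emph{covariant} is a linear combination $a$ of expressions obtained from the symbol $\Psi$ by iterating the operations $T_B$. It is a linear combination of open graphs $\one\to V_{[D]}$, and it defines a vector $a(\Xi)\in\bK$. By the preceding paragraph, the evaluation of any graph on covariants of $\Xi$ is a linear combination of values of $t_\Xi$, with coefficients that do not depend on $\Xi$.

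\subsection{Proof of uniqueness}

Let $\Xi$ and $\Xi'$ be minimal spectra with $t_\Xi=t_{\Xi'}$. We mark objects attached to $\Xi'$ with a prime. Let $\cR\subset\bK\oplus\bK'$ be the closure of the space of pairs $(a(\Xi),a(\Xi'))$, where $a$ runs over covariants. It is stable under the operations $T_B$. By Eq.~\eqref{eq:bound},
\begin{equation}\label{eq:agree}
\ev_G((u_v)_v)=\ev_G((u'_v)_v)\qquad\text{whenever all }(u_v,u'_v)\in\cR\,.
\end{equation}

For $B\ne[D]$, minimality gives $K_B=\bigoplus_{\lambda\ne0}K_B^\lambda$, where $K_B^\lambda$ is the eigenspace of $\theta r_B$ for the eigenvalue $\lambda$. This space is finite-dimensional. It is even if $\lambda>0$ and odd if $\lambda<0$. Let $E_B$ project $\bK$ onto the summands that have $B$ as a block, and let $E_B^\lambda$ project further onto $K_B^\lambda$ in that factor.

\begin{lem}\label{lem:proj}
For $B\ne[D]$, the operators $E_B\oplus E'_B$ and $E_B^\lambda\oplus E_B^{\prime\lambda}$ preserve $\cR$.
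\end{lem}

\begin{proof}
We use induction on $|B|$. Put $u=\prod_{\emptyset\ne A\subsetneq B}(1-E_A)\,\Xi$, and define $u'$ likewise. By the induction hypothesis, $(u,u')\in\cR$.

No proper subset of $B$ is a block in $u$. The projection of $u$ onto $\bK_B\ot\bK_{\bar B}$ is therefore $E_B\Xi$. By Eq.~\eqref{eq:T}, the operator $T_B(u,u,\cdot)$ acts as $\theta r_B$ on the factor $K_B$, and vanishes on the summands without such a factor. The bounded self-adjoint operator $T_B(u,u,\cdot)\oplus T_B(u',u',\cdot)$ preserves the closed subspace $\cR$, and so do its spectral projections. The projection at $\lambda\ne0$ is $E_B^\lambda\oplus E_B^{\prime\lambda}$. The projection onto all nonzero eigenvalues is $E_B\oplus E_B'$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{th:main}]
Equivalent spectra give the same function. In view of Props.~\ref{prop:approx} and \ref{prop:exist}, it remains to show that $\Xi$ and $\Xi'$ are equivalent.

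By Lem.~\ref{lem:proj} and Eq.~\eqref{eq:agree} for the dipole, the dimensions $\dim K_B^\lambda=\|E_B^\lambda\Xi\|^2/|\lambda|$ agree for the two spectra. We may thus identify $K_B^\lambda$ with $K_B^{\prime\lambda}$. For $\pi\ne\{[D]\}$ and eigenvalues $\boldsymbol\lambda=(\lambda_B)_{B\in\pi}$, consider the finite-dimensional tensor
\[
\Xi_{\pi,\boldsymbol\lambda}=\prod_{B\in\pi}E_B^{\lambda_B}\,\Xi\ \in\ \bigotimes_{B\in\pi}K_B^{\lambda_B}\,.
\]
By Lem.~\ref{lem:proj}, we have $(\Xi_{\pi,\boldsymbol\lambda},\Xi'_{\pi,\boldsymbol\lambda})\in\cR$.

Take any complete contraction of such tensors with their conjugates. Replace each contracted index of type $K_B^\lambda$ by $|B|$ parallel edges with the colors of $B$. This produces a colored graph, on which only one bundling contributes. Its evaluation is the given contraction, up to a sign that depends only on the pattern and on the signs of the eigenvalues. By Eq.~\eqref{eq:agree}, all complete contractions agree for $\Xi$ and $\Xi'$.

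By the first fundamental theorem of invariant theory \cite{Weyl}, complete contractions span the polynomial invariants of a finite family of tensors under a product of unitary groups. These invariants separate orbits, because the group is compact. So any finite family of the $\Xi_{\pi,\boldsymbol\lambda}$ is carried to the corresponding primed family by an element of $\prod_{B,\lambda}\mathsf U(K_B^\lambda)$. This product is compact, so a single element works for all of them.

Finally, $K_{[D]}$ and $K'_{[D]}$ are spanned by the remaining components of $\Xi$ and $\Xi'$. These are even vectors of equal norm.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Limits of quantum states and an operational metric}

Let $m:w\to w'$ be a linear combination of open graphs in which no line runs directly from an input to an output. We write $\|m\|_2^2$ for the linear combination of colored graphs obtained by gluing $m$ to $m^*$ along all inputs and outputs. On a quantum state, it evaluates to a squared Hilbert--Schmidt norm. We call $t$ \emph{reflection positive} if $t(\|m\|_2^2)\ge0$ for all such $m$.

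\begin{theo}\label{th:ordinary}
For a function $t$ satisfying \ref{C1}, the following are equivalent:
\begin{enumerate}
\item $t$ is a pointwise limit of the trace-invariants of finite-dimensional quantum states;
\item $t$ is reflection positive;
\item $t=t_\Xi$ for an ordinary spectrum $\Xi$.
\end{enumerate}
\end{theo}

\begin{proof}
The first statement implies the second, and the third implies the first by Prop.~\ref{prop:approx}. Assume the second. The choice $m=\sum_gz_g\,g\Psi^{\ot k}$ gives \ref{C2}. Hence $t=t_\Xi$ for a minimal spectrum $\Xi$.

Suppose that some $K_B$ has an odd part. Then $B\ne[D]$, and $u=E_B^\lambda\Xi\ne0$ for some $\lambda<0$. By Eq.~\eqref{eq:T},
\[
\langle u,T_B(u,u,u)\rangle=\lambda\|u\|^2<0\,.
\]
Lem.~\ref{lem:proj}, applied with $\Xi'=\Xi$, shows that $u$ is a limit of vectors $a(\Xi)$. The same strict inequality therefore holds for $a(\Xi)$, for some covariant $a$. Its left-hand side is then $t(\|\rho_{V_B}(a)\|_2^2)$, which contradicts reflection positivity.
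\end{proof}

We now turn to the metric question of Ref.~\cite{CCL}. Embed two states $\psi$ and $\phi$ in a common state space by local isometries. Let $\Delta_k(\psi,\phi)$ be the trace distance between the averages of $k$ copies of $U\psi$ and of $k$ copies of $U\phi$, where $U$ is a Haar-random local unitary. It is the optimal bias with which $k$ copies can be told apart without local reference frames. Put $\Delta=\sum_{k\ge1}2^{-k}\Delta_k$.

\begin{cor}\label{cor:metric}
The function $\Delta$ is a metric on the $\LU$-classes of states of all dimensions, and it depends only on trace-invariants. The completion of this metric space is compact, and its points are the equivalence classes of minimal ordinary spectra. Superpositions of hypergraph-tensor states are dense in it.
\end{cor}

\begin{proof}
By Schur--Weyl duality, $2\Delta_k(\psi,\phi)$ is the norm of the functional $g\mapsto\tr_{G(g)}(\psi)-\tr_{G(g)}(\phi)$ on the finite-dimensional $C^*$-algebra $\mathbb C[S_k^D]$. The same formula defines $\Delta$ on all characters, where it metrizes pointwise convergence. Apply Thms.~\ref{th:main} and \ref{th:ordinary} and Prop.~\ref{prop:approx}.
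\end{proof}

\subsection{Inequalities between trace-invariants}

Let $\mathcal A$ be the commutative $*$-algebra spanned by $\cG_D$. The product is the disjoint union, the dipole is identified with $1$, and $G^*$ is the mirror image of $G$.

\begin{cor}\label{cor:pos}
A self-adjoint $a\in\mathcal A$ is nonnegative on the quantum states of all dimensions if and only if, for every $\varepsilon>0$, there is an identity $a+\varepsilon=\sum_i\|m_i\|_2^2$ in $\mathcal A$ with finitely many terms.
\end{cor}

\begin{proof}
Such identities clearly imply nonnegativity. Conversely, let $\mathcal Q$ be the set of finite sums $\sum_i\|m_i\|_2^2$, inside the real algebra of self-adjoint elements. It contains $1$ and is stable under sums and under multiplication by squares, so it is a quadratic module. For $G=G(g)$, we have
\[
1-G^*G=\|g\Psi^{\ot k}-G\,\Psi^{\ot k}\|_2^2\in\mathcal Q\,.
\]
The real and imaginary parts of graphs are thus bounded with respect to $\mathcal Q$. They generate the algebra, so $\mathcal Q$ is Archimedean.

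By the representation theorem \cite[Thm.~5.4.4]{Ma}, an Archimedean quadratic module contains every element that is strictly positive on all real homomorphisms nonnegative on the module. Here these homomorphisms are the reflection positive functions satisfying \ref{C1}. By Thm.~\ref{th:ordinary} they are limits of states, so $a+\varepsilon\ge\varepsilon$ on each of them.
\end{proof}

\subsection{Symmetric states and Kronecker coefficients}

Let $S_\infty$ be the group of finitary permutations of the integers $1,2,\dots$. Call a function on $S_\infty^D$ \emph{exchangeable} if it is positive definite, equals $1$ at the identity, and is invariant under left and right multiplication by the diagonal subgroup. The spherical functions are the extreme exchangeable functions. The following multiplicativity principle is standard \cite{Ol,Ne2}; we include a proof.

\begin{prop}\label{prop:mix}
Every exchangeable function is an average of characters under a unique probability measure. In particular, the spherical functions are exactly the functions $t_\Xi$.
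\end{prop}

\begin{proof}
Two tuples lie in the same double coset if and only if their graphs agree up to dipoles. An exchangeable function $\varphi$ is therefore a linear functional on $\mathcal A$, bounded by $1$ on graphs. Lem.~\ref{lem:pos} gives $\varphi(b^*b\cdot x^*x)\ge0$ for every $b\in\mathcal A$ and every $x=\sum_gz_g\,g\Psi^{\ot k}$.

Taking $x=1$, we see that $\varphi$ is a bounded positive definite function on a commutative $*$-semigroup. By the Lindahl--Maserick theorem \cite[Thm.~4.2.8]{BCR}, it equals $\int t\,d\mu(t)$ for a unique probability measure $\mu$ on the bounded $*$-preserving functions satisfying \ref{C1}. For general $x$, we get $\int|t(b)|^2\,t(x^*x)\,d\mu(t)\ge0$ for all $b$. By the Stone--Weierstrass theorem, $t(x^*x)\ge0$ on the support of $\mu$, which is \ref{C2}.
\end{proof}

\begin{cor}\label{cor:dF}
For every $k$ and $\varepsilon>0$, there is an integer $n_0=n_0(D,k,\varepsilon)$ with the following property. Let $n\ge n_0$, and let $\Phi$ be a permutation-invariant unit vector in $(H_1\ot\cdots\ot H_D)^{\ot n}$, with arbitrary local dimensions. Then there is a probability measure $\mu$ on spectra such that
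\[
\Bigl|\langle\Phi,g\,\Phi\rangle-\int t_\Xi(g)\,d\mu(\Xi)\Bigr|\le\varepsilon\qquad\text{for all }g\in S_k^D\,.
\]
\end{cor}

\begin{proof}
Otherwise there are counterexamples $\Phi_n$ with $n\to\infty$. A subsequence of the functions $\langle\Phi_n,g\,\Phi_n\rangle$ converges pointwise to an exchangeable function. Prop.~\ref{prop:mix} then gives a contradiction.
\end{proof}

Odd factors cannot be omitted in this statement. If two parties each hold a Slater determinant, a transposition at one of them has expectation $-1$, whereas it is nonnegative on every ordinary spectrum.

\medskip

For Young diagrams $\lambda_1,\dots,\lambda_D$ of size $n$, the Kronecker coefficient is the dimension of the space of invariant vectors in the tensor product of the corresponding irreducible representations of $S_n$. When the number of rows is bounded, the nonzero coefficients are asymptotically described by the marginal spectra of quantum states \cite{CHM,Kl}. We can now remove this restriction.

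Say that diagrams of size $n\to\infty$ \emph{converge} to $(\alpha,\beta)$ if the length of the $i$-th row divided by $n$ tends to $\alpha_i$, and the length of the $j$-th column divided by $n$ tends to $\beta_j$, for all $i$ and $j$. Let $\chi_{\alpha,\beta}$ be the extreme character of $S_\infty$ given by Eq.~\eqref{eq:thoma}. We use two results of Vershik and Kerov \cite{VK}. First, the normalized characters of diagrams converging to $(\alpha,\beta)$ converge to $\chi_{\alpha,\beta}$. Second, the random diagram obtained by decomposing the restriction of $\chi_{\alpha,\beta}$ to $S_n$ converges to $(\alpha,\beta)$ in probability.

\begin{cor}\label{cor:kron}
A tuple $(\alpha^c,\beta^c)_{c\in[D]}$ is a limit of tuples of diagrams with nonzero Kronecker coefficient if and only if there is a spectrum such that, for every $c$, the nonzero eigenvalues of $r_{\{c\}}$ on the even and odd parts of $K_{\{c\}}$ are the nonzero entries of $\alpha^c$ and $\beta^c$, respectively.
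\end{cor}

\begin{proof}
Let $g$ be a cycle of length $k\ge2$ in color $c$ and the identity in the other colors. In any bundling of $G(g)$, the set $\{c\}$ is a block at every vertex. Hence the restriction of $t_\Xi$ to the $c$-th factor of $S_\infty^D$ is $\chi_{\alpha,\beta}$, where $\alpha$ and $\beta$ list the even and odd eigenvalues of $r_{\{c\}}$.

Suppose that a spectrum as in the statement is given. The restriction of $t_\Xi$ to $S_n^D$ is the matrix coefficient of a unit vector invariant under the diagonal. The squared norms of its isotypic components define a random tuple of diagrams whose Kronecker coefficient is nonzero. By the second result of Vershik and Kerov, this tuple converges in probability to $(\alpha^c,\beta^c)_c$.

Conversely, take diagrams converging to $(\alpha^c,\beta^c)_c$, and an invariant unit vector $v_n$ for each tuple. By Schur's lemma, the function $\langle v_n,g\,v_n\rangle$ restricts to the normalized character of $\lambda_c$ on the $c$-th factor. A subsequence converges to an exchangeable function $\int t_\Xi\,d\mu(\Xi)$, whose restriction to the $c$-th factor is $\chi_{\alpha^c,\beta^c}$. This character is extreme, so $\mu$-almost every $\Xi$ has the required eigenvalues.
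\end{proof}

For three diagrams, Ex.~\ref{ex:three} makes the answer explicit. The attainable limits are the even and odd eigenvalues of the three operators $\xi_c+\tau_c$, where $\xi_c$ is the reduced operator of $\xi$ on $K_{\{c\}}$.

\end{document}
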